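\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{From the Newton equation to the wave equation:\\ convergence across conservative shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the hyperbolic limit of a deterministic chain of atoms with a convex nearest-neighbour potential $W$. Blanc and Josien showed that, when $W'$ is convex and the strains stay bounded, a shock destroys the convergence to the nonlinear wave equation. We prove that, for other convex potentials, the chain converges strongly to a discontinuous solution of this equation. The selected shock conserves energy and violates the Lax condition, as predicted numerically by Herrmann and Rademacher. The result covers weak shocks across every non-degenerate convex-concave turning point of $W'$, and shocks of arbitrarily large Mach number for open sets of potentials. The initial data must contain the microscopic profile of the shock, up to a small error in $\ell^2$. The main step is a Lyapunov functional, which shows that a supersonic discrete shock wave is asymptotically stable as soon as its stress profile is log-concave.
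\end{abstract}

\section{Introduction}

\paragraph{Motivation} Can a chain of atoms obey the equations of elastodynamics when their solution is discontinuous? We examine this question in one dimension, with nearest-neighbour interactions and without noise or friction. The positions $X_j$, $j\in\Z$, solve the Newton equation
\begin{equation}\label{Newton}
\frac{d^2X_j}{dt^2}=W'(X_{j+1}-X_j)-W'(X_j-X_{j-1}).
\end{equation}
Under the scaling $t=N\tau$, $j=Nx$, $X=N\phi$, the formal limit is the wave equation $\partial_\tau^2\phi=\partial_x[W'(\partial_x\phi)]$. In the variables $z=(u,v)=(\partial_x\phi,\partial_\tau\phi)$, it reads
\begin{equation}\label{WE}
\partial_\tau u=\partial_x v,\qquad \partial_\tau v=\partial_x[W'(u)].
\end{equation}

For convex $W$, this limit was justified by Blanc, Le Bris and Lions \cite{BLL} while $\phi$ is smooth. Blanc and Josien \cite{BJ} then considered shocks. Assuming $W'''>0$ and a uniform bound on the strains, they proved that the chain does not converge to an entropy solution that has lost energy. They also showed that no travelling wave of such a chain joins two different strains, and they expected convergence to fail for essentially every $W'$ that is not affine on the range of the strains. For the integrable Toda chain, the oscillations that replace the shock are described in \cite{VDO,DM}, and a hydrodynamic limit for random data is obtained in \cite{AN}; in these works the limit is not governed by \eqref{WE}. Weak solutions of the wave equation have been derived from chains perturbed by noise \cite{MO}.

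There is, however, one kind of discontinuity that a Hamiltonian system can sustain, namely a shock that dissipates no energy. Such \emph{conservative} shocks occur when $W'$ has a turning point. Herrmann and Rademacher \cite{HR1} observed them in simulations of \eqref{Newton} and proposed a non-classical Riemann solver built on them. The corresponding travelling waves, called fronts, were constructed by Iooss \cite{Iooss} at small amplitude and by Herrmann and Rademacher \cite{HR2} at any amplitude. But the existence of one travelling wave says nothing about other initial data, nor about a shock that moves through a varying medium. To our knowledge, no front of \eqref{Newton} has been proved to be stable. The stability theorems \cite{FP,Miz,HM} concern solitary waves, and \cite{NW} follows small kinks over a long but finite time.

We prove that a supersonic front is asymptotically stable if its stress profile is log-concave. We check this property for all small fronts near a non-degenerate turning point, and for explicit fronts of any Mach number. We then show that the chain converges strongly, with a rate, to piecewise smooth solutions of \eqref{WE} whose shock is carried by such fronts. The speed and the strength of the shock may vary with time, and no a priori bound on the strains is assumed. Thus the Newton equation itself selects a kinetic relation in the sense of \cite{LeFloch}, and the convexity of $W'$ is essential to the non-convergence found in \cite{BJ}.

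\paragraph{Method} The convergence theorem is a Hamiltonian counterpart of the theorem of Goodman and Xin \cite{GX} on viscous limits. Here there is no dissipation, and perturbations decay only because the front outruns them. As in \cite{FP}, we measure this decay with exponential weights, and as in \cite{Miz}, we control the incoming perturbations by a localized energy identity. The new ingredient is the exact identity of Lemma~\ref{LemLyap}. It is written in integrated variables, as in Goodman's energy method \cite{Goodman}, and its weight is a logarithmic derivative of the wave, as in Martel's virial identity for the generalized Korteweg--de Vries equation \cite{Martel}. It requires neither integrability nor closeness to an integrable model.

\paragraph{Outline of the article} Section~\ref{SecPrel} introduces fronts and the discontinuous solutions of \eqref{WE} that we consider. The results are stated in Section~\ref{SecRes}. In Section~\ref{SecLin} we prove that log-concave fronts are linearly stable, and in Section~\ref{SecLog} we exhibit such fronts. Section~\ref{SecConv} contains the nonlinear argument.

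\section{Preliminaries}\label{SecPrel}

\subsection{General notations}
We denote by $\|w\|$ the $\ell^2$ norm of a sequence $w=(w_j)_{j\in\Z}$. Once an exponent $a>0$ is fixed, we set, for $\xi\in\R$,
\[
\|w\|_\xi^2:=\sum_j e^{2a(j-\xi)}|w_j|^2 .
\]
If $F$ is a function on $\R$, then $F[\xi]$ is the sequence $(F(j-\xi))_{j\in\Z}$. The tent function is $\Lambda(x):=(1-|x|)_+$, with Fourier transform $\widehat\Lambda(k)=(2-2\cos k)/k^2$.

\subsection{Hypotheses on $W$}
Throughout, $W\in\mathcal C^\infty(\R)$ and $W''\geq\alpha>0$. Only the values of $W$ on a compact interval play a role.

\subsection{The discrete system}
With $U_j=X_{j+1}-X_j$, $V_j=\dot X_j$ and $Z_j=(U_j,V_j)$, equation \eqref{Newton} becomes
\begin{equation}\label{Sys}
\dot Z=\cF(Z),\qquad \cF(Z)_j:=\big(V_{j+1}-V_j,\ W'(U_j)-W'(U_{j-1})\big).
\end{equation}
If $A$ is a bounded sequence with $\cF(A)\in\ell^2$, the Cauchy--Lipschitz theorem applies in $A+\ell^2$. The solution exists as long as $\|Z-A\|$ stays bounded.

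\subsection{Discrete shock waves}

\begin{definition}[Front]
A front with strains $u_l\neq u_r$ and speed $\sigma>0$ is a function $\cZ=(\cU,\cV)\in\mathcal C^1(\R,\R^2)$ such that $\cZ[\sigma t]$ solves \eqref{Sys}, $\cU(-\infty)=u_l$ and $\cZ(+\infty)=(u_r,0)$. Its stress profile is $P:=W'(\cU)-W'(u_r)$. The front is \emph{supersonic} if $\sigma^2>\max(W''(u_l),W''(u_r))$. It is \emph{log-concave} if $P$ does not vanish and $\log|P|$ is strictly concave.
\end{definition}

Replacing $W(u)$ by $W(-u)$ and $X$ by $-X$ if necessary, we assume $u_l>u_r$. After integration, the equations for a front are
\begin{equation}\label{Profile}
\sigma\cV(x)=-\int_{x-1}^xP,\qquad \sigma^2(\cU-u_r)=\Lambda*P .
\end{equation}
In particular $\cZ$ is smooth. Let $x\to-\infty$ in \eqref{Profile}, and use that $\int P'\,(\Lambda*P)=\int P\,(\Lambda*P)'$ because $\Lambda$ is even. This gives $\cV(-\infty)=-\sigma(u_l-u_r)$ and
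\begin{equation}\label{RH}
\sigma^2=\frac{W'(u_l)-W'(u_r)}{u_l-u_r},\qquad
\frac{W(u_l)-W(u_r)}{u_l-u_r}=\frac{W'(u_l)+W'(u_r)}2 .
\end{equation}
These are the Rankine--Hugoniot conditions for \eqref{WE} and for the energy $v^2/2+W(u)$. We also use the normalized form of \eqref{Profile},
\begin{equation}\label{Norm}
\Theta=\Lambda*g(\Theta),\qquad \Theta:=\frac{\cU-u_r}{u_l-u_r},\qquad
g(\theta):=\frac{W'(u_r+(u_l-u_r)\theta)-W'(u_r)}{W'(u_l)-W'(u_r)} .
\end{equation}
Here $g(0)=0$, $g(1)=1$, and the second condition in \eqref{RH} reads $\int_0^1g=1/2$. The front is supersonic if and only if $g'(0)<1$ and $g'(1)<1$. In that case $M(x):=\sup_{y\geq x}|\Theta(y)|$ satisfies $M(x)\leq qM(x-1)$ for large $x$, with $q<1$, and similarly at $-\infty$. Hence a supersonic front converges exponentially to its limits, together with its derivatives.

We use the following case of the existence theorem of \cite[Theorem 1.1]{HR2}; see also \cite{BFRW} for equation \eqref{Norm}.

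\begin{theorem}[Herrmann--Rademacher]\label{ThHR}
Let $u_r<u_*<u_l$ and $\sigma>0$ satisfy \eqref{RH}. If $W'$ is strictly convex on $[u_r,u_*]$ and strictly concave on $[u_*,u_l]$, there exists a front with strains $u_l,u_r$ and speed $\sigma$ such that $\cU$ is monotone.
\end{theorem}

Let $\cS_\xi(t)$ be the propagator, from time $0$ to time $t$, of \eqref{Sys} linearized at $\cZ[\xi+\sigma t]$. By translation invariance, $\cS_\xi(t)\cZ'[\xi]=\cZ'[\xi+\sigma t]$.

\begin{definition}[Stable branch]\label{DefBranch}
Let $I$ be a compact interval. Consider fronts $\cZ(\cdot\,;u_r)$, $u_r\in I$, with left strain $u_l=\cK(u_r)$ and speed $\sigma(u_r)$, depending on $u_r$ in a $\mathcal C^1$ way. They form a stable branch if there exist $a,t_*,C>0$ such that, for all $u_r\in I$:
\begin{enumerate}
\item[(B1)] $e^{4a}\sqrt{\max(W''(u_l),W''(u_r))}<\sigma$;
\item[(B2)] for $\pm x\geq0$, the functions $\cZ-\cZ(\pm\infty)$, $\cZ'$, $\cZ''$, $\partial_{u_r}(\cZ-\cZ(\pm\infty))$ and $\partial_{u_r}\cZ'$ are bounded by $Ce^{-10a|x|}$;
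\item[(B3)] for all $\xi\in\R$ and all $w$ with $\|w\|_\xi<\infty$, there exists $\beta\in\R$ with $|\beta|\leq C\|w\|_\xi$ and
\[
\big\|\cS_\xi(t_*)w+\beta\cZ'[\xi+\sigma t_*]\big\|_{\xi+\sigma t_*}\leq\tfrac14\|w\|_\xi .
\]
\end{enumerate}
\end{definition}

\subsection{The continuous system}

\begin{definition}[Conservative shock solution]\label{DefSol}
Fix a stable branch and $T>0$. Let $s\in\mathcal C^1([0,T])$ with $s(0)=0$, and let $z^\pm=(u^\pm,v^\pm)\in\mathcal C^2([0,T]\times\R)$ have compactly supported gradients and solve \eqref{WE} in the region $\pm(x-s(\tau))\geq0$. Set $z^\pm_*(\tau):=z^\pm(\tau,s(\tau))$. The function $z$ equal to $z^\pm$ for $\pm(x-s(\tau))>0$ is a conservative shock solution if, for all $\tau$,
\begin{equation}\label{Kinetic}
u_*^+\in I,\qquad s'=\sigma(u_*^+),\qquad u_*^-=\cK(u_*^+),\qquad v_*^-=v_*^+-s'\,(u_*^--u_*^+).
\end{equation}
\end{definition}

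By \eqref{RH}, $z$ is a weak solution of \eqref{WE} that conserves energy locally. Its shock is faster than sound on both sides, so it violates the Lax condition.

\begin{remark}[Existence]
Conditions \eqref{Kinetic} determine the evolution. One first solves \eqref{WE} for $z^+$, then the differential equation for $s$. One finally solves for $z^-$ with the boundary values \eqref{Kinetic}, which is a well-posed problem because both characteristic families leave the shock on its left. For instance, take a jump \eqref{Kinetic} with $u_*^+$ interior to $I$, and add a smooth perturbation with compact support in $\R\setminus\{0\}$. If the perturbation is small enough in $\mathcal C^1$, the classical theory \cite{LiYu} gives a conservative shock solution on any prescribed interval $[0,T]$.
\end{remark}

Let $\cZ_\tau:=\cZ(\cdot\,;u_*^+(\tau))+(0,v_*^+(\tau))$, so that $\cZ_\tau(\pm\infty)=z_*^\pm(\tau)$. Fix smooth functions $\chi^\pm$ with $\chi^++\chi^-=1$ and $\chi^\pm(x)=1$ for $\pm x\geq1$. The discrete counterpart of $z$, with its shock at the position $\xi$, is
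\begin{equation}\label{Ansatz}
A_j(t,\xi):=\cZ_\tau(j-\xi)+\sum_\pm\chi^\pm(j-\xi)\big(z^\pm(\tau,j/N)-z_*^\pm(\tau)\big),\qquad \tau=t/N .
\end{equation}
Thus $A_j(0,0)$ is the sampled datum $z(0,j/N)$, corrected by a layer that is independent of $N$ and decays exponentially in $|j|$.

\section{Results}\label{SecRes}

\subsection{Convergence in the presence of a shock}
To a solution of \eqref{Sys} we associate $z^N(\tau,x):=Z_{\lfloor Nx\rfloor}(N\tau)$.

\begin{theorem}\label{ThConv}
Let $z$ be a conservative shock solution on $[0,T]$. There exist $\epsilon_0,N_0,C>0$ with the following property. If $N\geq N_0$ and
\[
\epsilon:=\|Z(0)-A(0,0)\|\leq\epsilon_0,
\]
then the solution of \eqref{Sys} exists on $[0,NT]$, and there is a Lipschitz function $\xi$ such that, on this interval,
\begin{equation}\label{Main}
\|Z(t)-A(t,\xi(t))\|\leq C\big(\epsilon+N^{-1/2}\big),\qquad |\xi(t)-Ns(t/N)|\leq C\big(1+\epsilon\sqrt N\big).
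\end{equation}
In particular, the strains $U_j(t)$ are bounded uniformly in $N$, and
\begin{equation}\label{MainL2}
\sup_{\tau\in[0,T]}\|z^N(\tau)-z(\tau)\|^2_{L^2(\R)}\leq C\big(N^{-1}+\epsilon N^{-1/2}\big).
\end{equation}
\end{theorem}

The error $\epsilon$ need not tend to zero with $N$, and $z$ need not be close to a constant on either side of the shock. For constant outer states the estimate is global in time.

\begin{theorem}[Asymptotic stability of fronts]\label{ThStab}
Let $\cZ$ belong to a stable branch. If $\epsilon:=\|Z(0)-\cZ[0]\|$ is small enough, the solution of \eqref{Sys} is global, and there is a Lipschitz function $\xi$ such that $w:=Z-\cZ[\xi]$ satisfies
\[
\sup_{t\geq0}\|w(t)\|^2+\int_0^\infty\Big(|\dot\xi-\sigma|^2+\sum_je^{-4a|j-\xi|}|w_j|^2\Big)dt\leq C\epsilon^2 .
\]
The integrand tends to $0$ as $t\to\infty$.
\end{theorem}

\subsection{Existence of stable branches}
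The next two results show when Theorems~\ref{ThConv} and~\ref{ThStab} apply.

\begin{theorem}\label{ThCrit}
Every supersonic log-concave front belongs to a stable branch whose interval $I$ contains its right strain $u_r$ in its interior. Moreover, every potential sufficiently close to $W$ in $\mathcal C^4([u_r-1,u_l+1])$ has a stable branch over $I$, close to that of $W$.
\end{theorem}

\begin{theorem}\label{ThEx}
\begin{enumerate}
\item[(i)] Assume $W'''(u_*)=0$ and $W''''(u_*)<0$. Every $u_r\neq u_*$ close enough to $u_*$ is the right strain of a supersonic log-concave front, with $u_l=2u_*-u_r+O(|u_r-u_*|^2)$.
\item[(ii)] For every $m>1$ there is a potential having a supersonic log-concave front with Mach number $\sigma/\sqrt{W''(u_r)}=m$.
\end{enumerate}
\end{theorem}

For example, (i) applies to $W'(u)=u+\tanh u$ and to $W(u)=\frac12u^2-\frac14u^4+u^6$.

\subsection{The Riemann problem}

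\begin{corollary}\label{CorRiemann}
Fix a stable branch and $T>0$. Let $z_R=(u_r,v_r)$ with $u_r\in I$, and let $z_M$ be the left state associated with $z_R$ by \eqref{Kinetic}. Let $z_L$ be joined to $z_M$ by a left-going and a right-going rarefaction wave. Denote by $z$ the self-similar solution made of these two waves and of the conservative shock. Then there are solutions of \eqref{Sys} such that $\sup_{\tau\in[0,T]}\|z^N(\tau)-z(\tau)\|_{L^2}\to0$.
\end{corollary}

If $W'''(\cK(u_r))\neq0$, as in Theorem~\ref{ThEx}(i), these data $(z_L,z_R)$ fill a subset of $\R^4$ with non-empty interior. On this set $z$ is the solution proposed in \cite{HR1}.

\begin{remark}[Scope]
As in \cite{GX}, the shock layer is present at the initial time. We do not prove that it forms from a sharp step or from smooth data, although the simulations of \cite{HR1} indicate that it does form from a step. Nor do we claim that every front of Theorem~\ref{ThHR} is log-concave; log-concavity is a sufficient condition for stability.
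\end{remark}

\section{Linear stability}\label{SecLin}

This section proves Theorem~\ref{ThCrit}. Let $\cZ$ be a supersonic log-concave front. Since $\log P$ is strictly concave and has a finite limit at $-\infty$, the function $h:=-P'/P$ is positive and strictly increasing. In particular $\cU'<0$. Fix $b>0$ smaller than the rates of exponential convergence of $\cZ$, and such that $e^b\max(g'(0),g'(1))<1$. Then fix $a\in(0,b/10]$ satisfying (B1).

\subsection{A Lyapunov functional}
The equation linearized at $\cZ[\sigma t]$ is, for $w_j=(u_j,v_j)$,
\begin{equation}\label{Lin}
\dot u_j=v_{j+1}-v_j,\qquad \dot v_j=\kappa_ju_j-\kappa_{j-1}u_{j-1},\qquad \kappa_j(t):=W''(\cU(j-\sigma t)).
\end{equation}
We consider complex solutions in the space $\ell^2_a:=\{w:\|w\|_0<\infty\}$, on which the generator of \eqref{Lin} is bounded. We sum from the right, and we interleave particles and bonds on a single lattice:
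\[
y_{2j}:=\sum_{i\geq j}u_i,\qquad y_{2j+1}:=-\sum_{i>j}v_i,\qquad m_{2j}:=1,\qquad m_{2j+1}:=1/\kappa_j .
\]
The map $w\mapsto y$ is injective, and it is bounded for the weight $e^{aj}$. Equation \eqref{Lin} becomes
\begin{equation}\label{Half}
m_n\dot y_n=y_{n-1}-y_{n+1},\qquad n\in\Z .
\end{equation}
The translation mode $w=-\sigma\cZ'[\sigma t]$ corresponds to a \emph{positive} solution of \eqref{Half}, namely
\[
y^0_{2j}=\frac1\sigma\int_{x-1}^xP,\qquad y^0_{2j+1}=P(x),\qquad x=j-\sigma t .
\]

\begin{lemma}\label{LemWeight}
The ratios $y^0_{n+1}/y^0_n$ are bounded above and below by positive constants. The weights $\psi_n:=\dot y_n^0/y_n^0$ satisfy
\[
0<\psi_n<\psi_{n+1},\qquad \psi_{2j}+\psi_{2j+1}\leq Ce^{2a(j-\sigma t)} .
\]
\end{lemma}

\begin{proof}
As $P$ decreases, \eqref{Profile} gives
\[
P(x)\geq\alpha(\cU(x)-u_r)=\alpha\sigma^{-2}(\Lambda*P)(x)\geq\tfrac18\alpha\sigma^{-2}P(x-\tfrac12).
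\]
This bounds the ratios. By \eqref{Half}, $\psi_n$ is therefore bounded. It is $O(e^{bx})$ as $x\to-\infty$, and the upper bound follows since $2a\leq b$. Finally,
\[
\psi_{2j+1}=\sigma h(x),\qquad \psi_{2j}=\sigma\,\frac{\int_{x-1}^xhP}{\int_{x-1}^xP}.
\]
Since $h$ is positive and strictly increasing, $0<\psi_{2j-1}<\psi_{2j}<\psi_{2j+1}$.
\end{proof}

Consequently, $\cH(t,w):=\sum_nm_n\psi_n|y_n|^2$ is a continuous quadratic form on $\ell^2_a$, which vanishes only at $w=0$.

\begin{lemma}\label{LemLyap}
Every solution of \eqref{Lin} in $\ell^2_a$ satisfies
\begin{equation}\label{Lyap}
\frac d{dt}\cH(t,w(t))=-\sum_n(\psi_{n+1}-\psi_n)\,y^0_ny^0_{n+1}\left|\frac{y_{n+1}}{y^0_{n+1}}-\frac{y_n}{y^0_n}\right|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Set $d_n:=\psi_{n+1}-\psi_n$. By \eqref{Half}, $m_n\psi_n=(y^0_{n-1}-y^0_{n+1})/y^0_n$. Differentiating the two quotients, we obtain
\[
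\frac d{dt}(m_n\psi_n)=-d_{n-1}\frac{y^0_{n-1}}{y^0_n}-d_n\frac{y^0_{n+1}}{y^0_n}.
\]
On the other hand, a summation by parts gives
\[
\sum_nm_n\psi_n\frac d{dt}|y_n|^2=2\operatorname{Re}\sum_n\psi_n\overline{y_n}(y_{n-1}-y_{n+1})=2\operatorname{Re}\sum_nd_n\overline{y_n}y_{n+1}.
\]
The coefficient of $d_n$ in $\frac d{dt}\cH$ is thus
\[
-\frac{y^0_n}{y^0_{n+1}}|y_{n+1}|^2-\frac{y^0_{n+1}}{y^0_n}|y_n|^2+2\operatorname{Re}\overline{y_n}y_{n+1},
\]
which is \eqref{Lyap}. By Lemma~\ref{LemWeight}, all the series converge absolutely and locally uniformly in $t$.
\end{proof}

\subsection{Exponential decay}

\begin{proposition}\label{PropDecay}
There exist $C,\gamma>0$ such that, for all $\xi\in\R$, $t\geq0$ and real $w\in\ell^2_a$,
\[
\min_{\beta\in\R}\big\|\cS_\xi(t)w+\beta\cZ'[\xi+\sigma t]\big\|_{\xi+\sigma t}\leq Ce^{-\gamma t}\|w\|_\xi .
\]
\end{proposition}

\begin{proof}
Let $(\Sigma w)_j:=w_{j+1}$ and $\cM:=\Sigma\,\cS_0(1/\sigma)$. Equation \eqref{Lin} is periodic in time up to the shift $\Sigma$, so that $\cM^k=\Sigma^k\cS_0(k/\sigma)$ and $\cM\cZ'[0]=\cZ'[0]$.

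We first locate the essential spectrum. Let $\tilde\kappa$ be a smooth monotone function going from $W''(u_l)$ to $W''(u_r)$, and let $c^2:=\sup\tilde\kappa$. Replace $\kappa_j$ by $\tilde\kappa_j:=\tilde\kappa(j-\sigma t)$ in \eqref{Lin}, and denote by $\widetilde\cM$ the resulting monodromy operator. With $\omega_j:=e^{2a(j-\sigma t)}$, the energy $E:=\sum_j\omega_j(\tilde\kappa_j|u_j|^2+|v_j|^2)$ of the modified equation satisfies
\begin{align*}
\dot E&=-2a\sigma E+\sum_j\omega_j\dot{\tilde\kappa}_j|u_j|^2-2\operatorname{Re}\sum_j(\omega_{j+1}-\omega_j)\tilde\kappa_j\overline{u_j}v_{j+1}\\
&\leq\Big(-2a\sigma+\sigma\sup|\tilde\kappa'/\tilde\kappa|+c(e^{2a}-1)\Big)E .
\end{align*}
By (B1), the bracket is negative if $\tilde\kappa$ varies slowly enough. Then $\widetilde\cM$ has spectral radius $\rho<1$. Since $\kappa_j-\tilde\kappa_j\to0$ as $|j|\to\infty$, the two generators differ by a compact operator. By the Duhamel formula, $\cM-\widetilde\cM$ is compact. Hence the spectrum of $\cM$ in $\{|\mu|>\rho\}$ consists of isolated eigenvalues of finite algebraic multiplicity.

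Next, $\cH(1/\sigma,w)=\cH(0,\Sigma w)$. By Lemmas~\ref{LemWeight} and~\ref{LemLyap}, we get $\cH(0,\cM w)\leq\cH(0,w)$. Equality forces $y_n/y^0_n$ to be independent of $n$, that is, $w\in\mathbb C\cZ'[0]$. Therefore the only eigenvalue with $|\mu|\geq1$ is $\mu=1$, and its eigenspace is $\mathbb C\cZ'[0]$. If $\cM w=w+\cZ'[0]$, then $\cH(0,\cM^kw)=\cH(0,w+k\cZ'[0])$ is unbounded in $k$, which is impossible. So this eigenvalue is algebraically simple.

It follows that the operator induced by $\cM$ on $\ell^2_a/\mathbb C\cZ'[0]$ has spectral radius less than $1$. This proves the estimate when $\xi$ and $\sigma t$ are integers. The general case follows because the propagator is bounded on time intervals of length $1/\sigma$ and preserves the translation mode.
\end{proof}

\subsection{Proof of Theorem \ref{ThCrit}}

We first continue the front. Denote by $\Theta_0$ its normalized profile, and by $B$ the space of continuous functions $\zeta$ with $\sup e^{b|x|}|\zeta(x)|<\infty$. Consider
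\[
\Phi(\zeta,u_l;u_r,W):=\Theta_0+\zeta-\Lambda*g(\Theta_0+\zeta),
\]
where $g$ depends on $(u_l,u_r,W)$ through \eqref{Norm}. We have $g(0)=0$ and $g(1)=1$ for all values of the parameters. Hence $\Phi$ takes its values in $B$, and it is of class $\mathcal C^1$ when $W$ varies in $\mathcal C^4$.

At the given front, $D_\zeta\Phi\,\zeta=\zeta-\Lambda*(k\zeta)$ with $k:=g'(\Theta_0)>0$. Write $k=k_1+k_2$, where $e^b\sup|k_1|<1$ and $k_2$ has compact support. The operator $\zeta\mapsto\Lambda*(k_1\zeta)$ is a strict contraction of $B$, and $\zeta\mapsto\Lambda*(k_2\zeta)$ is compact. So $D_\zeta\Phi$ is a Fredholm operator of index $0$.

The function $F_0:=-k\Theta_0'$ is positive and satisfies $\Lambda*F_0=F_0/k$. If $\zeta$ is in the kernel of $D_\zeta\Phi$ and $F:=k\zeta$, then
\[
\frac12\iint\Lambda(x-y)F_0(x)F_0(y)\Big(\frac F{F_0}(x)-\frac F{F_0}(y)\Big)^2dx\,dy=\int\frac{F^2}k-\int F\,(\Lambda*F)=0 .
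\]
The kernel is thus $\R\Theta_0'$. The range has codimension one and is annihilated by $F_0$. Moreover, using $\int_0^1g=1/2$ and \eqref{RH},
\[
\int F_0\,\partial_{u_l}\Phi=\int\Theta_0'\,(\partial_{u_l}g)(\Theta_0)=-\partial_{u_l}\int_0^1g=-\frac{\sigma^2-W''(u_l)}{2(W'(u_l)-W'(u_r))}\neq0 .
\]
Hence $D_{(\zeta,u_l)}\Phi$ is an isomorphism from $\{\zeta\in B:\zeta(0)=0\}\times\R$ onto $B$. The implicit function theorem provides fronts that depend in a $\mathcal C^1$ way on $(u_r,W)$. The identities $\Theta'=\Lambda'*g(\Theta)$, $\Theta''=\Lambda''*g(\Theta)$ and \eqref{Profile} then give (B2), because $10a\leq b$. Condition (B1) is open.

It remains to check (B3). For the given front, Proposition~\ref{PropDecay} provides $t_*$ such that (B3) holds with $1/8$ in place of $1/4$. The bound on $\beta$ follows from $\inf_\xi\|\cZ'[\xi]\|_\xi>0$, which holds because $\cU'<0$. For nearby fronts, the speed, the operator $\cS_\xi(t_*)$ and the vector $\cZ'[\xi+\sigma t_*]$ are close to those of the given front in the weighted norms, uniformly in $\xi$. The same $\beta$ then gives (B3). \qed

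\section{Log-concave fronts}\label{SecLog}

This section proves Theorem~\ref{ThEx}.

\subsection{Weak shocks}
By symmetry we take $u_r<u_*$. The second condition in \eqref{RH} is equivalent to
\[
\int_{u_r}^{u_l}(u-u_r)(u_l-u)W'''(u)\,du=0 .
\]
We have $W'''(u)=W''''(u_*)(u-u_*)+O(|u-u_*|^2)$. By the intermediate value theorem, this equation has a solution $u_l=2u_*-u_r+O(|u_r-u_*|^2)$. Theorem~\ref{ThHR} provides a monotone front. Set
\[
\eps^2:=\frac{|W''''(u_*)|\,(u_l-u_r)^2}{12\,W''(u_*)} .
\]
A Taylor expansion gives $g''(\theta)=6\eps^2(1-2\theta)+O(\eps^3)$ on $[0,1]$. Therefore $g^{-1}(p)=p+\eps^2G(p)$, where $G(0)=G(1)=0$ and
\begin{equation}\label{G0}
G(p)=p(1-p)(1-2p)+O(\eps)\quad\text{in }\mathcal C^2([0,1]).
\end{equation}
In particular, the front is supersonic. The function $p(x):=g(\Theta(-x))$ increases from $0$ to $1$, and
\begin{equation}\label{Eqp}
\vartheta:=\Lambda*p=p+\eps^2G(p).
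\end{equation}
By \eqref{Eqp}, the sets $\{p=0\}$ and $\{p=1\}$ are open, so $0<p<1$. We must prove that $pp''-p'^2<0$ on the whole line, including the tails. In this subsection the constants do not depend on $\eps$.

\begin{lemma}\label{LemHarnack}
We have $0\leq p'\leq C\eps\,p(1-p)$.
\end{lemma}

\begin{proof}
Let $\Lambda_2(x):=(1-|x|)_+^3/6$, so that $\Lambda_2''=\Lambda-\delta_0$, and let $Q:=\Lambda_2*p$. As $p$ increases, $p(x)\leq24Q(x)$ and $12Q(x-1)\leq p(x)$. By \eqref{Eqp}, $Q''=\eps^2G(p)\leq C\eps^2Q$. Multiplying by $Q'\geq0$ and integrating from $-\infty$, we get $Q'\leq C\eps Q$. Since $\Lambda_2\geq1/48$ on $[-1/2,1/2]$,
\[
p'(x)\leq2\vartheta'(x)\leq2\int_{x-1}^{x+1}p'\leq96\big(Q'(x-\tfrac12)+Q'(x+\tfrac12)\big)\leq C\eps Q(x-1)\leq C\eps p(x).
\]
The same argument applied to $1-p(-x)$ gives $p'\leq C\eps(1-p)$.
\end{proof}

\begin{lemma}\label{LemDeconv}
Let $\nu\geq0$ be small and $\lambda:=\widehat\Lambda(i\nu)=1+\nu^2/12+O(\nu^4)$. There is a signed measure $\mu_\nu$ of mass $12+O(\nu^2)$, with $\int e^{c|s|}\,d|\mu_\nu|(s)\leq C$ for some $c,C>0$ independent of $\nu$, such that
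\begin{equation}\label{Deconv}
\vartheta''-\nu^2\vartheta=\mu_\nu*(\vartheta-\lambda p).
\end{equation}
\end{lemma}

\begin{proof}
The function $1-\widehat\Lambda$ has a double zero at $0$ and no other real zero, and it tends to $1$ at infinity in horizontal strips. By Rouch\'e's theorem, there is $c>0$ such that, for small $\nu$, the only zeros of $\lambda-\widehat\Lambda$ in $\{|\operatorname{Im}k|\leq2c\}$ are $\pm i\nu$. The symbol
\[
M_\nu(k):=\frac{(k^2+\nu^2)\widehat\Lambda(k)}{\lambda-\widehat\Lambda(k)}
\]
is therefore holomorphic in this strip. There it equals $(2-2\cos k)/\lambda+O((1+|k|)^{-2})$, uniformly in $\nu$; near $k=0$ the uniformity follows from the maximum principle. So $M_\nu$ is the Fourier transform of a measure $\mu_\nu$ made of three atoms and of a density bounded by $Ce^{-2c|s|}$. Its mass is $M_\nu(0)=12+O(\nu^2)$. By construction, $\Lambda''-\nu^2\Lambda=\mu_\nu*(\Lambda-\lambda\delta_0)$. We convolve this identity with $p$.
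\end{proof}

We use \eqref{Deconv} twice. First take $\nu=0$. By Lemma~\ref{LemHarnack},
\[
|G(p(x-s))-G(p(x))|\leq C\eps|s|e^{C\eps|s|}\,p(x)(1-p(x)).
\]
Hence $\vartheta''=12\eps^2G(p)+O(\eps^3p(1-p))$. On the other hand, $\vartheta''=(1+\eps^2G'(p))p''+\eps^2G''(p)p'^2$. With \eqref{G0}, we obtain
\begin{equation}\label{Back}
p''=12\eps^2p(1-p)\big(1-2p+O(\eps)\big).
\end{equation}
Thus $p''<0$, and \emph{a fortiori} $pp''-p'^2<0$, wherever $p\geq3/4$.

Estimate \eqref{Back} is not precise enough when $p$ is small. We now choose $\nu=O(\eps)$ such that $\lambda=1+\eps^2G'(0)$. Then $\vartheta-\lambda p=\eps^2\widetilde G(p)$, where
\[
\widetilde G(p):=G(p)-G'(0)p=-3p^2+2p^3+O(\eps p^2),\qquad |\widetilde G'(p)|\leq Cp .
\]
Lemma~\ref{LemHarnack} gives $|\widetilde G(p(x-s))-\widetilde G(p(x))|\leq C\eps|s|e^{C\eps|s|}p(x)^2$. By \eqref{Deconv},
\[
\vartheta''-\nu^2\vartheta=12\eps^2\widetilde G(p)+O(\eps^3p^2).
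\]
By Lemma~\ref{LemHarnack} and \eqref{Back}, the left-hand side equals $\lambda(p''-\nu^2p)+O(\eps^4p^2)$. Therefore
\[
p''=\nu^2p+12\eps^2(-3p^2+2p^3)+O(\eps^3p^2).
\]
Multiplying by $2p'\geq0$ and integrating from $-\infty$, we get
\[
p'^2=\nu^2p^2+12\eps^2(-2p^3+p^4)+O(\eps^3p^3).
\]
The terms in $\nu^2$ cancel in
\[
pp''-p'^2=-12\eps^2p^3\big(1-p+O(\eps)\big),
\]
which is negative wherever $p\leq3/4$. This proves (i).

\subsection{Strong shocks}
We prescribe the profile and deduce the potential. For $\nu>0$, the function $P(x):=(1+e^{\nu x})^{-1}$ is strictly log-concave, and $\Lambda*P=q(P)$ with
\[
q(p):=\int_{-1}^1\Lambda(s)\,\frac{pe^{\nu s}}{1-p+pe^{\nu s}}\,ds .
\]
The function $q$ is smooth on $[0,1]$, with $q'>0$, $q(0)=0$ and $q(1)=1$. Let $W$ be any smooth strongly convex potential such that $W'=q^{-1}$ on $[0,1]$. Then $\cU:=\Lambda*P$ solves \eqref{Profile} with $u_r=0$, $u_l=1$ and $\sigma=1$. Moreover,
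\[
\frac1{W''(0)}=\frac1{W''(1)}=\int\Lambda(s)e^{\nu s}ds=\Big(\frac{\sinh(\nu/2)}{\nu/2}\Big)^2 .
\]
The Mach number $\sinh(\nu/2)/(\nu/2)$ takes every value in $(1,\infty)$. This proves (ii). \qed

\section{Convergence of the chain}\label{SecConv}

We now prove Theorem~\ref{ThConv}. The function $\xi$ is constructed in Section~\ref{SubShift}. We write $\tau=t/N$, $\sigma(\tau)=s'(\tau)$, $A=A(t,\xi(t))$ and
\[
w:=Z-A,\qquad D:=|\xi-Ns(\tau)|,\qquad \eta:=\frac{1+D}N .
\]
In this section $x$ stands for $j-\xi(t)$, and all weights are evaluated at $x$. The error solves
\begin{equation}\label{Err}
\dot w=\cF(A+w)-\cF(A)+R,\qquad R:=\cF(A)-\frac{dA}{dt}.
\end{equation}

\subsection{Consistency}

\begin{lemma}\label{LemCons}
Assume $D\leq\sqrt N$ and $|\dot\xi-\sigma(\tau)|\leq1$. Then
\begin{equation}\label{Abounds}
|A_j-\cZ_\tau(x)|\leq C\Big(\eta+\frac{|x|}N\Big),\qquad \Big|\frac{dA_j}{dt}\Big|\leq C\Big(e^{-8a|x|}+\frac1N\Big),
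\end{equation}
and $R=(\dot\xi-\sigma(\tau))\cZ'_\tau[\xi]+R^{\rm in}+R^{\rm out}$, with
\[
|R_j^{\rm in}|\leq C\eta\,e^{-8a|x|},\qquad \|R^{\rm out}\|\leq C\eta N^{-1/2}.
\]
\end{lemma}

\begin{proof}
Set $z_j^\pm:=z^\pm(\tau,j/N)$. We have $|z^\pm_j-z^\pm_*|\leq C(|x|+D)/N$, and \eqref{Abounds} follows from \eqref{Ansatz} and (B2). Recall that $\cF(\cZ_\tau[\xi])=-\sigma(\tau)\cZ_\tau'[\xi]$.

For $|x|\leq2$, both $\cF(A)_j-\cF(\cZ_\tau[\xi])_j$ and $\frac d{dt}A_j+\dot\xi\cZ'_\tau(x)$ are $O(\eta)$. We put them in $R^{\rm in}$.

For $\pm x>2$, we have $A_j=z^\pm_j+(\cZ_\tau(x)-z^\pm_*)$, and the same holds at the sites $j-1$ and $j+1$. We use the inequality
\[
|W'(u+\alpha_1+\alpha_2)-W'(u+\alpha_1)-W'(u+\alpha_2)+W'(u)|\leq C|\alpha_1||\alpha_2|
\]
with $u=u_*^\pm$. Together with (B2), it gives
\[
\cF(A)_j=\cF(z^\pm)_j+\cF(\cZ_\tau[\xi])_j+O(\eta e^{-8a|x|}).
\]
By (B2) again,
\[
\frac{dA_j}{dt}=\frac1N\partial_\tau z^\pm(\tau,j/N)-\dot\xi\cZ'_\tau(x)+O(N^{-1}e^{-8a|x|}).
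\]
It remains to estimate $R_j^{\rm out}:=\cF(z^\pm)_j-N^{-1}\partial_\tau z^\pm(\tau,j/N)$. It vanishes outside a set of $O(N)$ sites. It is $O(N^{-2})$ where $z^\pm$ solves \eqref{WE}. The other sites lie between $\xi$ and $Ns$, so there are at most $1+D$ of them. At these sites the defect of $z^\pm$ in \eqref{WE} is $O(D/N)$, since it is Lipschitz and vanishes on the shock curve. Hence
\[
\|R^{\rm out}\|\leq CN^{-3/2}+C(1+D)^{3/2}N^{-2}\leq C\eta N^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Position of the shock and local estimate}\label{SubShift}

The weight $e^{ax}$ of (B3) cannot be used up to $x=+\infty$, where $w$ is only square-summable. We cut it at a large distance $L$, and we introduce a second norm, centred at $x=L$, which measures what comes in from the right:
\[
\varpi(x):=e^{ax}\min\big(1,e^{-3a(x-L)}\big),\qquad n(t):=\|\varpi w\|,\qquad f(t):=\|e^{-2a|x-L|}w\| .
\]
Note that $e^{-2a|x|}\leq\varpi\leq\min(e^{ax},e^{aL})$, and that $\varpi=e^{aL}e^{-2a|x-L|}$ for $x\geq L$.

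Below, $C$ is independent of $L$, while $C_L$ may depend on it. Neither depends on $N$, $\epsilon$, or the small number $\delta$ introduced next. We will fix $L$ first, then $\delta$, and finally $\epsilon_0$ and $N_0$.

Let $t_k:=kt_*$ and $J_k:=[t_k,t_{k+1}]\cap[0,NT]$. A subscript $k$ on $\tau,\xi,\sigma,n,f,\eta$ denotes the value at $t_k$. We set $\xi(0)=0$ and define $\xi$ by induction. Split $w(t_k)=w^\flat+w^\sharp$, where $w^\flat$ is the restriction to $\{x\leq L\}$. Then $\|w^\flat\|_{\xi_k}\leq n_k$. Let $\beta_k$ be the number that (B3) associates with the front $\cZ_{\tau_k}$, the position $\xi_k$ and the vector $w^\flat$. We put
\begin{equation}\label{Xi}
\dot\xi:=\sigma_k+\beta_k/t_*\quad\text{on }J_k .
\end{equation}
We say that $J_k$ is \emph{admissible} if $\|w\|\leq\delta$ and $D\leq\sqrt N$ on $J_k$. In that case
\begin{equation}\label{Beta}
|\beta_k|\leq Cn_k\leq C_L\|w(t_k)\|\leq C_L\delta,\qquad |\dot D|\leq|\dot\xi-\sigma(\tau)|\leq C\Big(n_k+\frac1N\Big).
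\end{equation}
In particular, Lemma~\ref{LemCons} applies, and $\eta$ is comparable to $\eta_k$ on $J_k$.

Let $\varrho>0$ be a bounded weight such that $\log\varrho$ is $2a$-Lipschitz. By \eqref{Err} and Lemma~\ref{LemCons},
\[
|\dot w_j|\leq C(|w_{j-1}|+|w_j|+|w_{j+1}|)+C(n_k+\eta_k)e^{-8a|x|}+|R^{\rm out}_j| .
\]
The Gr\"onwall lemma, applied forward or backward in time, gives for $t,t'$ in an admissible $J_k$
\begin{equation}\label{InStep}
\|\varrho w(t)\|\leq C\|\varrho w(t')\|+C\varrho(0)\,n_k+C\eta_k\sup\varrho .
\end{equation}
We apply this to $\varrho=\varpi$, to $\varrho=1$ and to $\varrho=e^{-2a|x-L|}$. On $J_k$, we obtain
\begin{equation}\label{InStep2}
n\leq Cn_k+C_L\eta_k,\qquad \|w\|\leq C_L(\|w(t_k)\|+\eta_k),\qquad f_k\leq Cf+Ce^{-2aL}n_k+C\eta_k .
\end{equation}

\begin{lemma}\label{LemContr}
If $J_k$ is admissible and $t_{k+1}\leq NT$, then
\[
n_{k+1}\leq\tfrac12n_k+Ce^{aL}f_k+C_L\eta_k .
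\]
\end{lemma}

\begin{proof}
Let $\bar\xi(t):=\xi_k+\sigma_k(t-t_k)$, so that $|\xi-\bar\xi|\leq|\beta_k|$. Let $\mathcal L(t)$ be the linearization of $\cF$ at $\cZ_{\tau_k}[\bar\xi(t)]$. We write \eqref{Err} as
\[
\dot w=\mathcal L(t)w+\frac{\beta_k}{t_*}\cZ'_{\tau_k}[\bar\xi(t)]+q .
\]
By Lemma~\ref{LemCons} and (B2),
\[
|q_j|\leq C\Big(\delta+|\beta_k|+\eta+\frac{|x|}N\Big)(|w_{j-1}|+|w_j|)+C(\beta_k^2+\eta)e^{-8a|x|}+|R_j^{\rm out}| .
\]
Since $(1+|x|)\varpi(x)\leq C_L$, we deduce from \eqref{Beta} and \eqref{InStep2} that $\|\varpi q\|\leq C_L\delta n_k+C_L\eta_k$.

The sequence $\cZ'_{\tau_k}[\bar\xi(t)]$ solves the linearized equation. Denoting by $\cS$ the propagator of $\mathcal L$ from $t_k$ to $t_{k+1}$, the Duhamel formula therefore reads
\[
w(t_{k+1})=\Big(\cS w^\flat+\beta_k\cZ'_{\tau_k}[\bar\xi(t_{k+1})]\Big)+\cS w^\sharp+\tilde q,
\]
where $\tilde q$ is the contribution of $q$. Over a time at most $t_*$, the propagator is bounded for the weight $\varpi$, independently of $L$, because $\log\varpi$ is $2a$-Lipschitz. Hence
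\[
\|\varpi\cS w^\sharp\|\leq Ce^{aL}f_k,\qquad \|\varpi\tilde q\|\leq C_L\delta n_k+C_L\eta_k .
\]
By (B3) and $\varpi\leq e^{ax}$, the first term has $\varpi$-norm at most $\frac14e^{a|\beta_k|}n_k$. We conclude by taking $\delta$ small.
\end{proof}

\subsection{Energy estimates}

Write $A_j=(\bar U_j,\bar V_j)$, $w_j=(u_j,v_j)$ and $R_j=(R_j^1,R_j^2)$. The relative stress and the relative energy are
\[
\pi_j:=W'(\bar U_j+u_j)-W'(\bar U_j),\qquad e_j:=\tfrac12v_j^2+W(\bar U_j+u_j)-W(\bar U_j)-W'(\bar U_j)u_j .
\]
On an admissible interval, $e_j$ is comparable to $|w_j|^2$. Let $\omega(x):=(1+e^{-4a(x-L)})^{-1}$, and set
\[
Y_k:=\|w(t_k)\|^2+N\eta_k^2 .
\]

\begin{lemma}\label{LemEnergy}
There exists $c_0>0$, independent of $L$, such that, on an admissible $J_k$,
\begin{align}
\frac d{dt}\sum_je_j&\leq Cn_k^2+C_L\frac{Y_k}N,\label{E1}\\
\frac d{dt}\sum_j\omega e_j+c_0f^2&\leq Ce^{-4aL}n_k^2+C_L\fr{Y_k}N.\label{E2}
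\end{align}
\end{lemma}

\begin{proof}
From \eqref{Err},
\[
\dot e_j=\pi_jv_{j+1}-\pi_{j-1}v_j+S_j,\qquad
S_j:=\pi_jR_j^1+v_jR_j^2+\big(\pi_j-W''(\bar U_j)u_j\big)\frac{d\bar U_j}{dt}.
\]
By Lemma~\ref{LemCons},
\[
|S_j|\leq Ce^{-8a|x|}\big(|w_j|^2+n_k^2+\eta^2\big)+C\Big(\frac{|w_j|^2}N+N|R_j^{\rm out}|^2\Big).
\]
We have $e^{-8a|x|}\leq e^{-4a|x|}\leq\varpi^2$ and $\omega e^{-8a|x|}\leq e^{-4aL}e^{-4a|x|}$. With \eqref{InStep2}, this shows that $\sum|S_j|$ and $\sum\omega|S_j|$ are bounded by the right-hand sides of \eqref{E1} and \eqref{E2}, respectively. This proves \eqref{E1}.

For \eqref{E2}, we compute
\[
\frac d{dt}\sum_j\omega e_j=-\dot\xi\sum_j\omega'e_j-\sum_j\big(\omega(x+1)-\omega(x)\big)\pi_jv_{j+1}+\sum_j\omega S_j .
\]
The function $\omega'$ is comparable to $e^{-4a|x-L|}$. Since $|\omega''|\leq4a\omega'$,
\[
\omega(x+1)-\omega(x)\leq e^{4a}\min\big(\omega'(x),\omega'(x+1)\big).
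\]
By (B1), we may choose $c(\tau)$ such that $c(\tau)-\sqrt{W''(u_*^+(\tau))}$ and $\sigma(\tau)-e^{4a}c(\tau)$ are bounded below by a positive constant. By \eqref{Abounds}, there are $L_0,\delta_0>0$, independent of $L$, such that $W''\leq c(\tau)^2$ between $\bar U_j$ and $\bar U_j+u_j$ whenever $L_0\leq x\leq\delta_0N$. At these sites $\pi_j^2\leq2c^2(e_j-v_j^2/2)$, whence
\[
|\pi_jv_{j+1}|\leq c\,\big(e_j-\tfrac12v_j^2+\tfrac12v_{j+1}^2\big).
\]
Their contribution to the second sum is at most $e^{4a}c\sum\omega'e_j$. By \eqref{Beta}, the first sum absorbs it and leaves a term $-c_0f^2$.

The sites $x<L_0$ contribute at most $Ce^{-4aL}\sum_{x\leq L_0+1}e^{4ax}|w_j|^2\leq Ce^{-4aL}n^2$. The sites $x>\delta_0N$ contribute at most $Ce^{-4a(\delta_0N-L)}\|w\|^2$, which is less than $\|w\|^2/N$ for large $N$. We conclude with \eqref{InStep2}.
\end{proof}

\subsection{Proof of Theorem \ref{ThConv}}

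Assume that $t_K\leq NT$ and that $J_0,\dots,J_{K-1}$ are admissible. Set
\[
\mathcal Q:=\epsilon^2+\frac1N\sum_{k<K}Y_k .
\]
We integrate \eqref{E2} on $[0,t_K]$ and use the last inequality in \eqref{InStep2}. This gives
\[
\sum_{k<K}f_k^2\leq Ce^{-4aL}\sum_{k<K}n_k^2+C_L\mathcal Q .
\]
By Lemma~\ref{LemContr}, $n_{k+1}^2\leq\frac12n_k^2+Ce^{2aL}f_k^2+C_L\eta_k^2$, and $n_0\leq e^{aL}\epsilon$. Summing over $k$, we obtain
\[
\sum_{k\leq K}n_k^2\leq Ce^{-2aL}\sum_{k<K}n_k^2+C_L\mathcal Q .
\]
We fix $L$ so large that $Ce^{-2aL}\leq1/2$. We then fix $\delta$ small enough for the preceding lemmas to hold. It follows that
\begin{equation}\label{SumN}
\sum_{k\leq K}n_k^2\leq C_L\mathcal Q .
\end{equation}
Integrating \eqref{E1} now yields $\|w(t_K)\|^2\leq C_L\mathcal Q$. Since $K\leq NT/t_*$, it follows from \eqref{Beta} and the Cauchy--Schwarz inequality that
\[
D(t_K)\leq C\sum_{k<K}\Big(n_k+\frac1N\Big)\leq C_L\big(1+\sqrt{N\mathcal Q}\big).
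\]
Altogether,
\[
Y_K\leq C_L\Big(\epsilon^2+\frac1N+\frac1N\sum_{k<K}Y_k\Big).
\]
The same inequality holds for every smaller index. By the discrete Gr\"onwall lemma,
\[
Y_K\leq C_L(\epsilon^2+N^{-1}).
\]

Estimates \eqref{Beta} and \eqref{InStep2} hold on $J_K$ as long as $\|w\|\leq\delta$ and $D\leq\sqrt N$. They give $\|w\|\leq C_L\sqrt{Y_K}$ and $D\leq C_L\sqrt{NY_K}$. If $\epsilon_0$ is small and $N_0$ is large, these bounds are strictly smaller than $\delta$ and $\sqrt N$. So $J_K$ is admissible. By induction, the solution exists on $[0,NT]$ and satisfies \eqref{Main}.

Finally, \eqref{Ansatz} and (B2) imply $\sum_j|A_j-z(\tau,j/N)|^2\leq C(1+D)$. Hence
\[
\|z^N(\tau)-z(\tau)\|_{L^2}^2\leq\frac CN\big(\|w\|^2+1+D\big),
\]
which is \eqref{MainL2}. \qed

\subsection{Proofs of Theorem \ref{ThStab} and Corollary \ref{CorRiemann}}

\begin{proof}[Proof of Theorem \ref{ThStab}]
When $z^\pm$ are constant, $A=\cZ[\xi]$ and $R=(\dot\xi-\sigma)\cZ'[\xi]$ exactly. The terms containing $\eta$ or $1/N$ disappear from the estimates above, and no condition on $D$ is needed. In the proof of \eqref{E2}, the bound $W''\leq c^2$ holds for all $x\geq L_0$. Thus \eqref{SumN} and \eqref{E1} give
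\[
\|w(t_K)\|^2+\sum_{k\leq K}n_k^2\leq C\epsilon^2,
\]
with $C$ independent of $K$. The induction therefore runs for all times. We conclude with \eqref{Xi}, \eqref{InStep2} and $\varpi\geq e^{-2a|x|}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorRiemann}]
For $\ell>0$, replace the left-going and the right-going rarefaction by smooth expansive simple waves, initially supported in $[-4\ell,-3\ell]$ and $[-2\ell,-\ell]$ respectively. These waves are global classical solutions, and they move away from each other. They never reach the shock, since the leading edge of the second one has speed $\sqrt{W''(u_l)}<\sigma$. We obtain a conservative shock solution $z^\ell$. Each of its characteristics is a translate, by at most $4\ell$, of a characteristic of $z$. Hence $z^\ell\to z$ in $L^\infty([0,T];L^2)$ as $\ell\to0$. We apply Theorem~\ref{ThConv} to $z^\ell$ with $\epsilon=0$, and we let $\ell=\ell_N$ tend to $0$ slowly enough.
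\end{proof}

\end{document}
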